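\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\K{\mathcal{K}}
\def\LL{\mathcal{L}}
\def\NN{\mathcal{N}}
\def\SL{{\rm SL}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{Large}
\centerline{\bf Badly approximable matrices and the Littlewood conjecture:}
\centerline{\bf the critical logarithm and the exact dimension}
\end{Large}
\vskip+1cm

\begin{small}
\centerline{\bf Abstract.}
For $m+n\ge3$ and small $c$ we prove that the real $m\times n$ matrices $Y$ with
$$
\liminf_{|q|\to\infty}\ \Pi(q)\,(\ln\Pi(q))^{m+n-2}\prod_{i=1}^m\|Y_iq\|=c,\qquad \Pi(q)=\prod_{j=1}^n\max(1,|q_j|),
$$
form a set of Hausdorff dimension exactly $mn-\kappa_{m,n}c$, with an explicit constant $\kappa_{m,n}$. The loss of dimension is the same when the entries lie in a sufficiently large regular Cantor set.
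\end{small}
\vskip+1cm

{\bf 1.} Littlewood's conjecture asserts that $\liminf_{q\to\infty}q\|q\alpha\|\,\|q\beta\|=0$ for all real $\alpha,\beta$, where $\|\cdot\|$ is the distance to $\Z$. By Gallagher's theorem \cite{G}, for almost every pair this remains true with the extra factor $\ln^2q$. Using the method of Peres and Schlag \cite{PS}, Moshchevitin \cite{M} found pairs with
$$
\liminf_{q\to\infty}\,(q\ln^2q)\|q\alpha\|\,\|q\beta\|>0 .
$$
Bugeaud and Moshchevitin \cite{BM} showed that such pairs form a set of full dimension. Badziahin \cite{B} replaced $\ln^2q$ by $\ln q\,\ln\ln q$, while the factor conjectured by Badziahin and Velani \cite{BV} is $\ln q$. For $m$ numbers, and for one linear form in $m$ variables, Fregoli and Kleinbock \cite{FK} obtained the factor $(\ln q)^{m-1}\ln\ln q$. For $m\times n$ matrices Fregoli \cite{F} obtained the power $m+n-1$ of the logarithm.

We reach the power $m+n-2$ for matrices of every size, and we compute the dimension. Put $d=m+n\ge3$ and $N=mn$. For a matrix $Y$ with rows $Y_1,\dots,Y_m$ let
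$$
\LL(Y)=\liminf_{q\in\Z^n,\ |q|\to\infty}\Pi(q)(\ln\Pi(q))^{d-2}\prod_{i=1}^m\|Y_iq\| .
$$
Give the simplex $\Sigma_m=\{x_i\ge0,\ x_1+\dots+x_m=1\}$ the measure $dx_1\cdots dx_{m-1}$ (a unit mass if $m=1$), and put
$$
\kappa=\kappa_{m,n}=\frac{2^{d-1}}{\zeta(d)}\int_{\Sigma_m}\int_{\Sigma_n}\frac{dx\,dy}{\max_ix_i+\max_jy_j}.
$$
For example, $\kappa_{2,1}=8\ln(4/3)/\zeta(3)$ and $\kappa_{3,1}=48\ln(256/243)/\zeta(4)$.

{\bf Theorem 1.}\,\,{\it There is $c_0=c_0(m,n)>0$ such that for $0\le c\le c_0$
$$
\dim\{Y:\LL(Y)=c\}=\dim\{Y:\LL(Y)\ge c\}=mn-\kappa c .
$$
These dimensions do not change if all entries of $Y$ are required to be badly approximable.}

So $\{\LL>0\}$ has full dimension, and the values of $\LL$ fill an interval. With any smaller power of the logarithm the corresponding set has dimension at most $mn-\kappa c_0$. Hence $m+n-2$ is the exact threshold for full dimension. For ordinary badly approximable numbers and matrices, formulas of this kind are known to first order in $c$ (Hensley \cite{H}, Simmons \cite{S}). Here there is no error term.

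Call a probability measure $\lambda$ on binary sequences {\it $s$-regular} if $\lambda(I)\asymp2^{-sy}$ for all cylinders $I$ of length $y$ with $\lambda(I)>0$. Let $\K\subset[0,1]$ be the set of numbers given by the sequences in its support.

{\bf Theorem 2.}\,\,{\it There are $c_0>0$ and $s_0<1$, depending only on $m,n$, such that for every $s$-regular measure with $s\ge s_0$ and for $0\le c\le c_0$}
$$
\dim\{Y\in\K^N:\LL(Y)=c\}=\dim\{Y\in\K^N:\LL(Y)\ge c\}=Ns-\kappa c .
$$

We do not compute $c_0$, and we do not determine the dimension for large $c$. In particular we do not prove that $\LL$ is always finite, which would imply Littlewood's conjecture.

As in \cite{PS,M} we remove dangerous sets one after another. The new point is that the removed mass is put back in such a way that two marginals of the measure do not increase. The upper bound is an entropy argument, related in spirit to the high entropy method used in \cite{EKL}.

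Below $\log=\log_2$. The constants $C,\gamma>0$ and the implied constants depend only on $m,n$, except that bounds for a measure may involve the constants in its regularity condition. The word ``large'' and the symbol $o(1)$ may depend on all fixed parameters. We identify entries with their binary sequences. This does not affect dimensions and makes cylinders open and closed. A {\it cube of level $y$} is obtained by fixing the first $y$ digits of every entry.

\vskip+0.5cm
{\bf 2.} This section contains three lemmas on lattices. Let $X=\SL_d(\R)/\SL_d(\Z)$, with its Haar probability measure and the distance induced by a right invariant Riemannian metric. Put $S(f)=\sup|f|+{\rm Lip}\,f$.

A {\it site} is a nonzero vector $\sigma=(t_1,\dots,t_d)$ of nonnegative integers with
$$
|\sigma|:=t_1+\dots+t_m=t_{m+1}+\dots+t_d .
$$
We index the entries of $Y$ by $e=(i,j)$, $i\le m<j$, and call $\sigma_e=t_i+t_j$ the {\it level} of $e$. Let $a=a(\sigma)\ge b=b(\sigma)$ be the two largest of the $N$ levels. Choose an entry of level $a$ and call it the {\it top entry}. Put
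$$
g_\sigma={\rm diag}(2^{t_1},\dots,2^{t_m},2^{-t_{m+1}},\dots,2^{-t_d}),\qquad
u(Y)=\begin{pmatrix}1&Y\\0&1\end{pmatrix},
$$
$$
\Lambda_\sigma(Y)=g_\sigma u(Y)\Z^d,\qquad \langle f\rangle_\sigma=\int_{[0,1]^N}f(\Lambda_\sigma(Y))\,dY .
$$
Adding $2^{-\sigma_e}h$ to $Y_e$ multiplies $\Lambda_\sigma(Y)$ by the elementary matrix $u_e(h)$. So $\langle\cdot\rangle_\sigma$ is invariant under all $u(x)$. We use three known facts.

(A) We have $|\langle f\rangle_\sigma-\int_Xf|\ll2^{-\gamma\min\sigma}S(f)$. This also holds for real $t_l$ and for $d=2$. It is Theorem 1.3 of Kleinbock and Margulis \cite{KM}. Their proof applies to functions with bounded derivatives and gives a constant linear in a $C^k$ norm; the Lipschitz form follows by smoothing.

(B) A unitary representation of $\SL_2(\R)\ltimes\R^2$ without nonzero $\R^2$-invariant vectors is tempered on $\SL_2(\R)$. The representation $L^2_0(\SL_2(\R)/\SL_2(\Z))$ is tempered too. In a tempered representation $|(u(h)\varphi,\varphi)|\ll|h|^{-1/2}(\|\varphi\|_2+\|\partial\varphi\|_2)^2$, where $\partial$ generates ${\rm SO}(2)$. See \cite[Chapter V]{HT}, \cite{I}, \cite{CHH}.

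(C) For a symmetric set $B\subset\R^d$ let $n_B$ count the pairs $\pm w$ of primitive lattice points in $B$. By the formulas of Siegel \cite{Si} and Rogers \cite{R},
$$
\int_Xn_B=\frac{{\rm vol}\,B}{2\zeta(d)},\qquad \int_Xn_Bn_{B'}=\int_Xn_B\int_Xn_{B'}+\int_Xn_{B\cap B'} .
$$

The first lemma holds even when $\min\sigma$ is small. The passage to intermediate homogeneous spaces in this situation also appears in \cite{BFG}.

{\bf Lemma 1.}\,\,{\it If $e=(i,j)$ and $2\le|h|\le2^{\gamma\min(t_i,t_j)}$, then}
$$
\big|\langle f\cdot f\circ u_e(h)\rangle_\sigma-\langle f\rangle_\sigma^2\big|\ll|h|^{-1/2}S(f)^2 .
$$

Proof. Take $C$ large. For one of the numbers $r=C^k\log|h|$, $0\le k\le d$, no $t_l$ lies in $(r,Cr]$. Let $I=\{l:t_l>Cr\}$. For small $\gamma$ it contains $i$ and $j$. Let $J,J'$ be the sets of the remaining indices $\le m$ and $>m$. Ordering the indices as $J,I,J'$, consider the group
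$$
G'=\left\{\begin{pmatrix}1&*&*\\0&g&*\\0&0&1\end{pmatrix}:\ g\in\SL_I(\R)\right\}=\SL_I(\R)\ltimes H .
$$
It contains all $u(Y)$. The orbit $X'=G'\Z^d$ is fibred over $\SL_I(\R)/\SL_I(\Z)$, and the fibres are compact $H$-orbits. Write $g_\sigma=g'g''$, where $g''\in\SL_I(\R)$ is diagonal with exponents $t''_l=t_l+O(r)$, and $g'$ is scalar on $I$ with $\|g'\|\le2^{O(r)}$.

Let $\omega$ be the law of $g''u(Y)\Z^d$. It is invariant under all $u(x)$. Since $\SL_m(\Z)\times\SL_n(\Z)$ preserves Lebesgue measure on the torus of matrices $Y$, the measure $\omega$ is also invariant under the conjugate of this group by $g''$. This conjugate contains the elementary matrices with the number $2^{-t''_l}$ in position $(k,l)$, $k\in J$, $l\in I$, $l\le m$, or in position $(l,k)$, $k\in J'$, $l\in I$, $l>m$. So $\omega$ is invariant under a normal subgroup $H'\subset H$ such that $H/H'$ is a torus, with representatives at distance $\ll2^{-Cr/2}$ from $1$.

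The average of $\omega$ over $H/H'$ is $H$-invariant and has the same projection to the base as $\omega$. Applying (A) in the base to the fibre average of a function $F$, we get
$$
\Big|\int F\,d\omega-\int_{X'}F\Big|\ll2^{-\gamma'Cr}S(F),
$$
with $\gamma'>0$ independent of $C$. For $F=f\circ g'$ and $F=(f\cdot f\circ u_e(h))\circ g'$ the errors are $\ll S(f)/|h|$ and $\ll S(f)^2/|h|$, if $C$ is large.

The matrix $g'$ commutes with the copy of $\SL_2(\R)$ on the indices $i,j$. So it remains to see that $L^2_0(X')$ is tempered for this copy. For $l\ne i,j$ take those of the groups $V\simeq\R^2$ in positions $(l,i),(l,j)$ or $(i,l),(j,l)$ which lie in $G'$. By (B) the orthogonal complement of the $V$-invariant vectors is tempered, and hence so is the closed span of these complements. The groups $V$ generate $G'$ if $|I|\ge3$, and $H$ if $|I|=2$. So the remaining part of $L_0^2(X')$ is zero or $L^2_0(\SL_2(\R)/\SL_2(\Z))$. Lemma 1 is proved.

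For a set $\mathcal E$ of one, two or three entries and for $r\ge1$ define
$$
\NN f(\Lambda)=\sup\Big|\mathop{\rm mean}_{x\in[-2^r,2^r]^{\mathcal E}}\big(f(u(x)\Lambda)-\langle f\rangle_\sigma\big)\prod_{e\in\mathcal E}U_e(x)\Big| .
$$
The supremum is over functions $|U_e|\le1$ such that $U_e$ does not depend on $x_e$. Clearly $S(\NN f)\le2^{O(r)}S(f)$. Suppose that a box is obtained by fixing $\sigma_e-r$ digits of each $Y_e$, $e\in\mathcal E$, and all digits of the other entries. If $|\mathcal E|\ge2$, then at every point $Y$ of the box
\begin{equation}\label{box}
\Big|\mathop{\rm mean}_{\rm box}\big(f(\Lambda_\sigma)-\langle f\rangle_\sigma\big)\prod U_e\Big|\le8\,\NN f(\Lambda_\sigma(Y)).
\end{equation}
If $|\mathcal E|=1$ and $f\ge0$, the mean of $f(\Lambda_\sigma)$ over the box is at most $2\langle f\rangle_\sigma+2\NN f(\Lambda_\sigma(Y))$.

{\bf Lemma 2.}\,\,{\it If $\min(t_i,t_j)\ge Cr$ for all $(i,j)\in\mathcal E$, then $\langle\NN f\rangle_\sigma\ll2^{-\gamma r}S(f)$.}

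Proof. For $|\mathcal E|=1$ Lemma 1 bounds $\langle(\NN f)^2\rangle_\sigma$. We continue by van der Corput's method. Let $\langle f\rangle_\sigma=0$, $S(f)=1$, $e\in\mathcal E$, and let $\NN'$ correspond to $\mathcal E\setminus\{e\}$. Put $f_{h,h'}=f\circ u_e(h)\cdot f\circ u_e(h')$. Shift $x_e$ by $h\in[0,H]$, average over $h$, and remove $U_e$ by the Cauchy--Schwarz inequality. This gives
$$
(\NN f)^2(\Lambda)\ll H2^{-r}+\mathop{\rm mean}_{h,h'}\Big(|\langle f_{h,h'}\rangle_\sigma|+\mathop{\rm mean}_{x_e}\NN'f_{h,h'}(u_e(x_e)\Lambda)\Big).
$$
By invariance, Lemma 1 and induction, $\langle(\NN f)^2\rangle_\sigma\ll H2^{-r}+H^{-1/2}+H^C2^{-\gamma r}$. Take for $H$ a small power of $2^r$ and decrease $\gamma$. Lemma 2 is proved.

The next lemma carries such bounds over to other measures $P$, of mass at most one. The {\it density of the window} $(x,y]$ of an entry $g$ at the point $Y$ is $2^{y-x}$ times the conditional probability of the observed digits $x+1,\dots,y$ of $Y_g$, given the first $x$ digits of $Y_g$ and all other entries. We say that $Y$ is {\it $(\eta,r)$-regular at the position $a$ of $g$} if for $r\le r'\le a/4$ the window $(a-r',a+r']$ has density at most $2^{\eta r'}$.

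{\bf Lemma 3.}\,\,{\it For every $A$ there is $\eta>0$ with the following property. Suppose that
\begin{equation}\label{frost}
P(Q)\ll2^{-(N-\eta)y}\quad\text{for all $y$ and all cubes $Q$ of level }y .
\end{equation}
Let $F:X\to[0,1]$ satisfy $S(F)\le2^{Ar}$ and $\langle F\rangle_\sigma\le2^{-r}$. Let $\Omega$ be the set of points which are $(\eta,r)$-regular at the position $a(\sigma)$ of the top entry. Then $\int_\Omega F(\Lambda_\sigma)\,dP\ll_A2^{-r/2}$.}

Proof. We may assume that $A\ge10$ and $r$ are integers and that $r$ is large. Let $g$ be the top entry. Put $F_0=F$, $r_k=(3A)^kr$, $R_k=12Ar_k$ and
$$
M_k=\mathop{\rm mean}_{|h|\le2^{R_k}}F_k\circ u_g(h),\qquad F_{k+1}=\min\big(1,(2^{r_k}M_k-2)_+\big).
$$
We stop at the first $k$ with $R_k>\delta_0|\sigma|$, where $\delta_0=\delta_0(m,n)$ is small. Both exponents of $g$ are at least $|\sigma|/d$, so Lemma 1 applies before this moment. If $S(F_k)\le2^{Ar_k}$ and $\langle F_k\rangle_\sigma\le2^{-r_k}$, then $S(F_{k+1})\ll2^{(25A+1)r_k}$. Chebyshev's inequality gives $\langle F_{k+1}\rangle_\sigma\ll2^{(2A+2)r_k-R_k/2}$. So both bounds hold for $k+1$.

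Fix all entries except $g$, and fix a cylinder $I$ of length $a-R_k$. If $F_{k+1}(\Lambda_\sigma)<1$ somewhere on $I$, the Lebesgue mean of $F_k(\Lambda_\sigma)$ over $I$ is at most $6\cdot2^{-r_k}$. This function varies by at most $2^{-r_k}$ on cylinders of length $a+R_k$. Hence
$$
\int_\Omega F_k(\Lambda_\sigma)\,dP\le\int_\Omega F_{k+1}(\Lambda_\sigma)\,dP+7\cdot2^{\eta R_k-r_k}.
$$
For the last $k$, the function $F_k(\Lambda_\sigma)$ varies by $O(2^{-r_k})$ on cubes of level $y=a+(A+1)r_k\ll_Ar_k$. By (\ref{frost}) its integral is $\ll2^{\eta y-r_k}$. Summing over $k$ with small $\eta$, we obtain Lemma 3.

Put $\gamma_1=\gamma/16$. We use Lemmas 2 and 3 through the following statement.

{\bf Corollary.}\,\,{\it For every $C'$ there is $\eta>0$ with the following property. Let $P$ satisfy (\ref{frost}) and let $\ell$ be large. Suppose that Lemma 2 applies with some $r\le C'\ell$, that $0\le f\le1$, and that $2^{-\gamma r}S(f)\le2^{-\gamma\ell/2}$. Let $\Delta(Y)\ni Y$ be the box obtained by fixing, in each entry $g$, a prescribed number of digits, at least $\sigma_g-C'\ell$ and possibly all. Then the points which are $(\eta,\gamma_1\ell)$-regular at the position $a(\sigma)$ of the top entry and satisfy
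$$
\mathop{\rm mean}_{\Delta(Y)}\NN f(\Lambda_\sigma)>2^{-\gamma_1\ell}
$$
have $P$-measure $\ll_{C'}2^{-\gamma_1\ell}$.}

Indeed, this mean is at most $2^NF(\Lambda_\sigma(Y))$, where $F$ is the mean of $\NN f\circ u(x)$ over a symmetric box with $|x_g|\le2^{C'\ell}$. We have $\langle F\rangle_\sigma\ll2^{-\gamma\ell/2}$ and $S(F)\le2^{O(C'\ell)}$. Apply Lemma 3 with $\gamma\ell/4$ in place of $r$, and then Markov's inequality.

\vskip+0.5cm
{\bf 3.} Now we define the dangerous sets and reduce the theorems to two lemmas. For every site and every entry $e=(i,j)$,
\begin{equation}\label{wedge}
a/2\le b\le a\asymp|\sigma|,\qquad 2b-a\le d\big(\min(t_i,t_j)+(b-\sigma_e)_+\big).
\end{equation}
To see this, let $t,t'$ be the largest exponents with index $\le m$ and $>m$. Then $a=t+t'$ and $b\ge\max(t,t')$, which gives the first part. Put $z=t_i+(b-\sigma_e)_+$. Then $t'\ge b-z$, so all exponents with index $\le m$ except the largest one are at most $z$. Hence $t\ge t'-(m-1)z$ and $a\ge2b-(m+1)z$. The argument for $t_j$ is the same.

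Fix $c>0$ and put
$$
\delta_\sigma=\frac{c}{(|\sigma|\ln2)^{d-2}},\qquad p_\sigma=\frac{2^{d-1}c\ln2}{\zeta(d)\,|\sigma|^{d-2}} .
$$
Then
\begin{equation}\label{sums}
\sum_{a(\sigma)=a,\ b(\sigma)=b}p_\sigma\ll\frac ca,\qquad
\sum_{\sigma_e=x}p_\sigma\ll c,\qquad
\sum_{a(\sigma)\le T}p_\sigma=(\kappa c\ln2+o(1))T .
\end{equation}
The first bound holds because the levels of two different entries are independent linear forms in $\sigma$. In the second sum $|\sigma|\ge x/2$. For $m,n\ge2$ it has $O((x+1)k^{d-4})$ terms with $|\sigma|=k$. Otherwise it has $O(k^{d-3})$ such terms, and $k\le x$. The third sum is a Riemann sum in the coordinates $\sigma=|\sigma|(x,y)$, $x\in\Sigma_m$, $y\in\Sigma_n$.

Let $\mathcal D$ be a fundamental parallelepiped for the integer points of the hyperplane $x_1+\dots+x_d=0$. Let $B(\delta)$ consist of all $w\in\R^d$ such that $0<|w_1\cdots w_d|\le\delta$ and the orthogonal projection of $(\log|w_l|)_l$ to this hyperplane lies in $\mathcal D$. This set is star-shaped, and its images under the matrices $g_\sigma^{-1}$ are disjoint. Its volume is $2^d(\ln2)^{d-1}\delta$. So ${\rm vol}\,B(\delta_\sigma)=2\zeta(d)p_\sigma$.

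Call a lattice {\it dangerous at $\sigma$} if it has a nonzero point in one of the following sets:

(i) the set $B((1+|\sigma|^{-1/2})\delta_\sigma)$, provided that $\min\sigma\ge\sqrt{|\sigma|}$;

(ii) the box $|w_i|\le1/2$ $(i\le m)$, $|w_j|\le C\rho^{1/n}$ $(j>m)$, provided that $2^{t_j}\rho^{1/n}\ge1/C$ for all $j>m$. Here we take $\rho=\delta_\sigma/\ln|\sigma|$, and if $\min\sigma<2\sqrt{|\sigma|}$ we also take $\rho=\delta_\sigma$.

{\it If $\LL(Y)<c$, then $\Lambda_\sigma(Y)$ is dangerous at $\sigma$ for infinitely many $\sigma$.} Indeed, let $Q=\Pi(q)$ be large and $Q\prod\|Y_iq\|<\delta:=c(\ln Q)^{2-d}$. Put $\rho=\delta/\ln\ln Q$ if the left side is at most this number, and $\rho=\delta$ otherwise. Choose $\xi_i\in[\|Y_iq\|,1/2]$ with $Q\prod\xi_i=\rho$. There is a site with
$$
t_i=\lfloor-\log2\xi_i\rfloor,\qquad t_{m+j}=\log\big(\max(1,|q_j|)\rho^{-1/n}\big)+O(1).
$$
It has $|\sigma|=\log Q+O(\log\log Q)$. Condition (ii) holds at this site, unless $\rho=\delta$ and $\min\sigma\ge2\sqrt{|\sigma|}$. In that case all $q_j\ne0$, and the logarithms of the absolute values of all coordinates of the lattice point are $O(\log|\sigma|)$. Then (i) holds at a site at distance $O(\log|\sigma|)$ from $\sigma$.

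Let $f_\sigma:X\to[0,1]$ be equal to $1$ on the $|\sigma|^{-d}$-neighbourhood of the dangerous lattices and to $0$ outside the $2|\sigma|^{-d}$-neighbourhood, with $S(f_\sigma)\ll|\sigma|^d$. By (A) and (C), part (i) contributes at most $(1+o(1))p_\sigma$ to $\langle f_\sigma\rangle_\sigma$. A nonzero point of $\Lambda_\sigma(Y)$ in a slightly enlarged box (ii) has $q\ne0$. There are $O(2^{|\sigma|}\rho)$ possible vectors $q$, and each occurs on a set of Lebesgue measure $O(2^{-|\sigma|})$. Therefore, for large $|\sigma|$,
\begin{equation}\label{mean}
\langle f_\sigma\rangle_\sigma\ll p_\sigma,\qquad\text{and}\qquad
\langle f_\sigma\rangle_\sigma\le(1+o(1))p_\sigma\ \text{ if }\min\sigma\ge2\sqrt{|\sigma|}.
\end{equation}

In the next two statements $c>0$ and $1-s$ are small in terms of $m,n$.

{\bf Lemma 4.}\,\,{\it There is a nonzero measure on $\{Y\in\K^N:\LL(Y)\ge c\}$ which gives every cube of level $T$ a mass at most $2^{-(Ns-\kappa c-o(1))T}$.}

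{\bf Lemma 5.}\,\,{\it We have $\dim\{Y\in\K^N:\LL(Y)>c\}\le Ns-\kappa c$.}

These lemmas imply Theorem 2. The upper bound follows from Lemma 5 applied to $c'\uparrow c$. The measure of Lemma 4 vanishes on sets of dimension less than $Ns-\kappa c$. By Lemma 5 it vanishes on $\{\LL>c'\}$ for all $c'>c$. So it is carried by $\{\LL=c\}$, which gives the lower bound. For $c=0$ use the measure $\lambda^N$.

Theorem 1 follows by taking for $\lambda$ Lebesgue measure, and then the following measures on badly approximable numbers. Fix a large $k$. If $I$ is a dyadic interval of length $2^{-hk}$, then $3I$ contains at most one rational $p/q$ with $3q^2<2^{hk}$. Keep exactly $2^k-3$ of the $2^k$ equal parts of $I$, all at distance at least $2^{-(h+1)k}$ from this rational, and give them equal mass. The limit measure is $s$-regular with $s=k^{-1}\log(2^k-3)\to1$. On its support $q\|q\alpha\|\ge2^{-2k}/3$ for all $q$.

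\vskip+0.5cm
{\bf 4.} Here we prove Lemma 4. For a site with top entry $e$ put
$$
\tau=a+b,\qquad L=\lceil K\log\tau\rceil,\qquad R=7L,\qquad\varepsilon=\tau^{-0.9}.
$$
We choose first a large constant $C_1$ and put $C_2=C_1+35$. Then we choose $\eta$ from the Corollary, then a large $K$, then small $c$ and $1-s$, and finally a large $\tau_0$. The constants in $O(L)$ do not depend on $K$.

Consider the boxes obtained by fixing $\sigma_g+L$ digits of each entry $g$. Let $E_\sigma$ be the union of those on which $\Lambda_\sigma$ is somewhere dangerous at $\sigma$. Then ${\bf1}_{E_\sigma}\le f_\sigma(\Lambda_\sigma)$.

Call $\sigma$ {\it ordinary} if $2b-a>C_1L$, and {\it extreme} otherwise. Put $\hat p_\sigma=\langle f_\sigma\rangle_\sigma$ in the first case and $\hat p_\sigma=\tau^{0.01}\langle f_\sigma\rangle_\sigma$ in the second. By (\ref{sums}) and (\ref{mean}), the sum of $\hat p_\sigma$ over the sites with a given large value of one of $a,b,\tau$ is $O(c)$. Also
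\begin{equation}\label{near}
\sum_{a(\sigma)\le T}\hat p_\sigma\le(\kappa c\ln2+o(1))T,\qquad
\sum_{(a',b')=(a,b)+O(L)}\tau^{0.01}\langle f_{\sigma'}\rangle_{\sigma'}=o(\varepsilon).
\end{equation}
Here and below primes refer to the site $\sigma'$.

{\it The construction.} Let $\F_e(x,y)$ be generated by the first $x$ digits of $Y_e$ and the first $y$ digits of all other entries. Start with $P=\lambda^N$ and go through the sites with $\tau\ge\tau_0$ in order of increasing $\tau$. At the site $\sigma$ replace $P$ by $wP$, where
$$
w={\bf1}_{E_\sigma^c}(1+h)(1+h'),\qquad0\le h\le(1+2\varepsilon)\hat p_\sigma,\qquad0\le h'\le4\varepsilon\hat p_\sigma .
$$
We require that $h$ is $\F_e(a+2R,b+2R)$-measurable, that $h'$ is $\F_e(a+C_2L,b+C_2L)$-measurable, and that
\begin{equation}\label{marg}
wP\le P\ \text{ on }\F_e(a-R,\infty),\quad\text{and, for ordinary $\sigma$, on }\F_e(\infty,b-R).
\end{equation}
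We shall show that this can be done with a loss of mass
\begin{equation}\label{loss}
\ll\hat p_\sigma\tau^{-1.7}+\tau^{-d}.
\end{equation}

This suffices. The losses are summable, so the mass stays above $1/2$ when $\tau_0$ is large. By (\ref{marg}), the steps with $a-R\ge T$ do not increase the mass of a cube $Q$ of level $T$. By (\ref{near}), at all times
\begin{equation}\label{cube}
P(Q)\le2^{(\kappa c+o(1))T}\lambda^N(Q).
\end{equation}
A weak limit point of the measures satisfies (\ref{cube}) and vanishes on all $E_\sigma$ with $\tau\ge\tau_0$. This is the measure required in Lemma 4.

Relative to any entry $g$, each of the three factors of $w$ has a {\it type} $(x,y)$ such that it is $\F_g(x,y)$-measurable. The indicator has type $(\sigma_g+L,\sigma^g+L)$, where $\sigma^g=\max_{g'\ne g}\sigma_{g'}$. The types of the other two factors are the pairs given above if $g=e$, and the reversed pairs if $g\ne e$. In all cases $x+y\le\tau+2C_2L$.

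{\it Densities of windows.} Fix entries $g,e_1$ and large integers $y/2\le x<y$. Let $\G$ be generated by the first $y$ digits of all entries and, if $e_1\ne g$, by all digits of $Y_{e_1}$. Define $\G^-$ in the same way, but with only $x$ digits of $Y_g$. Let $M$ be $2^{y-x}$ times the largest conditional probability, given $\G^-$, of a word in the positions $(x,y]$ of $Y_g$. We claim that as long as $\tau\le3y$,
\begin{equation}\label{pot}
\Psi:=\int M\,dP\ll2^{\eta'(y-x+\log y)},
\end{equation}
where $\eta'$ is as small as we wish when $c$ and $1-s$ are small.

Initially $\Psi\ll2^{(1-s)(y-x)}$. Note that $2^{x-y}\Psi$ is the largest mass of the event that a $\G^-$-measurable guess of the word is correct. So $\Psi$ is monotone in the restriction of $P$ to $\G$. Let $W$ be a large constant multiple of $K\log y$, and consider the step at a site $\sigma$ with top entry $e$. There are four cases.

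1) One of $a,b$ lies in $[x-W,y+W]$. Then $\Psi$ is multiplied by at most $1+3\hat p_\sigma$. Together these steps give a factor $\exp O(c(y-x+W))$.

2) We have $a>y+W$, and $e\ne e_1$ or $e_1=g$ or $b>y+W$. In the last case $\sigma$ is ordinary, since $2b-a=3b-\tau>3W$. So $\G$ is contained in one of the algebras in (\ref{marg}), and $\Psi$ does not increase.

3) We have $a>y+W$, $e=e_1\ne g$ and $b<x-W$. Then $w$ is $\G^-$-measurable, so $M$ does not change. An earlier factor which is not $\G^-$-measurable involves at most $\tau+2C_2L-x\le a-R$ digits of $Y_e$. So $M$ is $\F_e(a-R,\infty)$-measurable, and $\Psi$ does not increase.

4) We have $a<x-W$. Again $M$ does not change. A factor which involves digits of $Y_g$ beyond $x$ involves at most $b-R$ digits of the other entries. So $M$ is $\F_g(\infty,b-R)$-measurable. By (\ref{marg}), $\Psi$ does not increase, unless $g=e$ and $\sigma$ is extreme. In that case all sites treated so far have $a'\le2\tau/3\le a+C_1L$. Then no factor involves digits beyond $x$, and the initial bound for $\Psi$ still holds.

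This proves (\ref{pot}).

{\it The measure near a site.} Now let $\sigma$ be the next site, $e$ its top entry, and $E=E_\sigma$. Let $\Delta$ be an atom of $\F_e(a-R,b-R)$. We view it as a product, with $Y_e$ on the first side and all other entries on the second.

Put $S_0=\emptyset$. For $1\le k\le4$ let $S_k$ consist of $\sigma$ and the earlier sites $\sigma'$ with
$$
\sigma'_e>a-2kL,\qquad(\sigma')^e>b-2kL .
$$
Call the indicators belonging to $S_4\setminus\{\sigma\}$ {\it mixed}. Call another earlier factor mixed if its type $(x,y)$ relative to $e$ has $x>a-R$ and $y>b-R$. For extreme $\sigma$ we omit the second inequality in both definitions.

By $\tau'\le\tau$ and (\ref{wedge}), all mixed factors come from sites with $(a',b')=(a,b)+O(L)$. Every other factor depends on only one side of $\Delta$. So on $\Delta$
$$
P=\Phi_1\Phi_2\,\pi,\qquad\pi=\Phi_0\cdot(\mu\times\nu),
$$
where $\Phi_0,\Phi_1,\Phi_2$ are the products of the mixed indicators, of the mixed factors $1+h$ and of the mixed factors $1+h'$. For extreme $\sigma$ the measure $\mu$ is the restriction of $\lambda$. By (\ref{near}),
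$$
1\le\Phi_1\le1+\varepsilon,\qquad1\le\Phi_2\le1+\varepsilon^2 .
$$
From $\tau'\le\tau$ we also see that $\Phi_0,\Phi_1$ are $\F_e(a+C_2L,b+C_2L)$-measurable. Moreover $\Phi_0$ involves at most $b+2R$ digits on the second side and, for ordinary $\sigma$, at most $a+2R$ digits on the first.

Let $P^-$ be the measure just before the first step with $\tau'\ge\tau-CL$, where $C$ is so large that $P^-$ has no mixed factors. Then $P^-$ is a product measure on $\Delta$. The later factors contribute at most $\exp O(cL)$, so
\begin{equation}\label{dom}
P\le\tau P^-,\qquad\mu\times\nu\le\tau P^- .
\end{equation}

We claim that for all product sets $A\times B\subset\Delta$, where $A$ is the whole first side if $\sigma$ is extreme,
\begin{equation}\label{cut}
\pi\big((A\times B)\cap E\big)\le(1+2\varepsilon)\hat p_\sigma\,\pi\big((A\times B)\setminus E\big)+{\rm err}(\Delta),
\end{equation}
and that $\sum_\Delta{\rm err}(\Delta)$ satisfies the bound (\ref{loss}).

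First we discard two exceptional sets. Consider the two sides of the normalized measure $P^-|_\Delta$ at the levels $a+C_2L$ and $b+C_2L$. On each side discard the cylinders where the density with respect to normalized Lebesgue measure exceeds $\tau^{N(d+2)}$. Such a density is a product of at most $N$ conditional densities of windows of single entries. Each of these has integral at most $\tau$ by (\ref{pot}) with $e_1=e$, since a coarser conditioning can only decrease $\Psi$. So the total $P^-$-mass discarded is $\ll\tau^{-d-1}$. For extreme $\sigma$ nothing is discarded on the first side.

Next, for $\sigma'\in S_4$ form $\NN f_{\sigma'}$ at the site $\sigma'$ with $r=L$. For ordinary $\sigma$ take $\mathcal E=\{e,e'\}$, where $e'\ne e$ has level $(\sigma')^e$. Lemma 2 applies by (\ref{wedge}), if $C_1$ is large. For extreme $\sigma$ take $\mathcal E=\{e\}$; then $e$ is the top entry of $\sigma'$. Discard $\Delta$ if the mean of some $\NN f_{\sigma'}(\Lambda_{\sigma'})$ over $\Delta$ exceeds $2^{-\gamma_1L}$.

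To bound this loss, apply the Corollary to the measure $P^-$ made uniform inside the cubes of level $y=a+C_2L$. Condition (\ref{frost}) follows from (\ref{cube}). By (\ref{pot}) with $e_1=g$, the points which are not regular have mass
$$
\ll\sum_{r'\ge\gamma_1L}2^{\eta'(r'+O(L))-\eta r'}\ll2^{-\eta\gamma_1L/2}.
$$
Since $|S_4|\le\tau^d$ and $K$ is large, the mass discarded is again $\ll\tau^{-d-1}$. By (\ref{dom}) both exceptional sets contribute $O(\tau^{-d})$ to the errors. So we may assume that $A\times B$ avoids them.

The following recursion is of the kind used in the Lov\'asz local lemma. Put
$$
D_k=(A\times B)\setminus\bigcup_{\sigma'\in S_4\setminus S_k}E_{\sigma'},\qquad Z_k=(\mu\times\nu)(D_k).
$$
Then $Z_0=\pi((A\times B)\setminus E)$ and $Z_4\le\tau P^-(\Delta)$. Let $\sigma'\in S_k$ with $1\le k\le3$, or let $\sigma'=\sigma$ and $k=0$.

Suppose that $\sigma$ is ordinary. On each atom of $\F_e(\sigma'_e-L,(\sigma')^e-L)$ the set $D_{k+1}$ is a product set. Replace the two sides of the restriction of $\mu\times\nu$ to this set by their densities at the levels $a+C_2L$ and $b+C_2L$. This does not change the mass of $E_{\sigma'}$. Now use ${\bf1}_{E_{\sigma'}}\le f_{\sigma'}(\Lambda_{\sigma'})$ and (\ref{box}), and sum over the atoms. We get
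\begin{equation}\label{rec}
(\mu\times\nu)(D_{k+1}\cap E_{\sigma'})\le\langle f_{\sigma'}\rangle_{\sigma'}Z_{k+1}+O\big(\tau^{2N(d+2)+1}2^{-\gamma_1L}P^-(\Delta)\big).
\end{equation}
Suppose that $\sigma$ is extreme. With the other entries fixed, a cylinder of $Y_e$ of length $\sigma'_e-L$ lies in $D_{k+1}$ or misses it. The conditional $\lambda$-density of the next $2L$ digits is $\ll2^{2(1-s)L}$. So the remark after (\ref{box}) gives (\ref{rec}) with an extra factor $\tau^{0.01}$ on the right.

For large $K$ the errors in (\ref{rec}) sum over $\sigma'$ to at most $\xi=\tau^{-d}P^-(\Delta)$. With (\ref{near}) we obtain
$$
\pi((A\times B)\cap E)\le\hat p_\sigma Z_1+\xi,\qquad Z_k\le Z_0+\varepsilon Z_{k+1}+\xi\quad(k=1,2,3).
$$
Hence $Z_1\le(1+2\varepsilon)Z_0+\varepsilon^3\tau P^-(\Delta)+2\xi$. This proves (\ref{cut}).

{\it Putting the mass back.} Let $\alpha,\beta$ be measures on a product of two finite sets, with $\alpha(A\times B)\le\beta(A\times B)+\xi$ for all $A,B$. Then there is a measure $\beta'\le\beta$ of mass at least $|\alpha|-\xi$ whose two marginals do not exceed those of $\alpha$. This is the max-flow min-cut theorem for the network whose outer capacities are the marginals of $\alpha$ and whose inner capacities are $\beta$. Indeed, every cut has capacity at least $|\alpha|-\alpha(A\times B)+\beta(A\times B)$ for some $A,B$.

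Put $\tilde p=(1+2\varepsilon)\hat p_\sigma$. On each $\Delta$ apply this fact twice, using (\ref{cut}). First take $\alpha={\bf1}_E\pi$ and $\beta=\tilde p\,{\bf1}_{E^c}\pi$ on $\F_e(a+2R,b+2R)$. Then take $\alpha=(\Phi_1-1){\bf1}_E\pi$ and $\beta=\varepsilon\tilde p\,{\bf1}_{E^c}\pi$ on $\F_e(a+C_2L,b+C_2L)$. For extreme $\sigma$ treat the first side as a single point.

We obtain measures $v{\bf1}_{E^c}\pi$ and $v'{\bf1}_{E^c}\pi$, where $0\le v\le\tilde p$ and $0\le v'\le\varepsilon\tilde p$ are measurable for the respective algebras. The inequalities between the marginals hold for all measurable sets. Indeed, the densities with respect to $\mu\times\nu$ do not involve any further digits on the side in question. Define
$$
w={\bf1}_{E^c}\Big(1+\frac{v+v'}{(1+\varepsilon^2)\Phi_1}\Big),\qquad h=\frac{v}{(1+\varepsilon)(1+\varepsilon^2)} .
$$
Then $w={\bf1}_{E^c}(1+h)(1+h')$ with $0\le h'\le v-h+v'\le4\varepsilon\hat p_\sigma$, and $h,h'$ have the required measurability. Also
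$$
wP-P\le(v+v'){\bf1}_{E^c}\pi-\Phi_1{\bf1}_E\pi ,
$$
which gives (\ref{marg}). The mass lost on $\Delta$ is $\ll\varepsilon^2\hat p_\sigma P(\Delta)+{\rm err}(\Delta)$. This gives (\ref{loss}), and Lemma 4 is proved.

\vskip+0.5cm
{\bf 5.} It remains to prove Lemma 5. Suppose that it is false. Then for some $Q_0$ and $\varepsilon_0>0$ the closed set
$$
\mathcal A=\Big\{Y\in\K^N:\ \Pi(q)(\ln\Pi(q))^{d-2}\prod\|Y_iq\|\ge c\ \text{ whenever }\Pi(q)\ge Q_0\Big\}
$$
has dimension greater than $Ns-\kappa c+\varepsilon_0$. By Frostman's lemma it carries a probability measure $P$ which gives cubes of level $y$ a mass $\ll2^{-(Ns-\kappa c+\varepsilon_0)y}$.

Let $T$ be a large power of two. Make $P$ and $\lambda^N$ uniform inside the cubes of level $T$, and write $\E$ for the integral with respect to $P$. Then (\ref{frost}) holds, and
\begin{equation}\label{D}
D:=\E\ln\frac{dP}{d\lambda^N}\le(\kappa c-\varepsilon_0)T\ln2+O(1).
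\end{equation}
We choose first a large constant $K_1$, then a small $\eta$, then a much smaller $\eta_1$, and then $c$ and $1-s$. We often use the following remark. If $\varrho$ is the ratio of the conditional $P$-probability of an observed word to its probability under another law determined by the same conditioning, then $\E\varrho^{-1}\le1$.

{\it Choice of the scale.} For a power of two $\ell$, split the first $T$ digits into blocks of length $\ell$. Let $\varrho_{e,i}$ be the conditional density, with respect to $\lambda$, of the $i$-th block of $Y_e$, given the earlier digits of $Y_e$ and all other entries. The chain rule gives $\sum_i\E\ln\varrho_{e,i}\le D$. Put
$$
\theta(\ell)=\sum_e\sum_i\E(\ln\varrho_{e,i}-\eta_1\ell)_+ .
$$
By the remark $\theta(\ell)\le N(D+T)\ll T$. Also $\theta(2\ell)\le\theta(\ell)$. Fix a small $\delta>0$ and a large power of two $M$. By the pigeonhole principle there is $\ell\asymp_{\delta,M}\log^2T$ such that
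\begin{equation}\label{pig}
\theta(\ell)\le\theta(W)+\delta T,\qquad W=M\ell .
\end{equation}

Call a position of the entry $g$ {\it bad} at $Y$ if it lies in a run of $k$ consecutive $\ell$-blocks with $\sum\ln\varrho_{g,i}>2\eta_1k\ell$, for some $k\ge1$. A finite family of intervals has a subfamily with the same union and overlap at most two. So the expected number of bad positions is at most $2\theta(\ell)/\eta_1$. Let $\beta_\sigma$ be the probability that the position $\sigma_g$ of $g$ is bad for some $g$. By (\ref{sums}),
\begin{equation}\label{beta}
\sum_{a(\sigma)\le T}p_\sigma\beta_\sigma\ll c\,\theta(\ell)/\eta_1 .
\end{equation}

Outside an event of probability $\beta_\sigma+o(1)$, the point $Y$ is $(\eta,\gamma_1\ell)$-regular at the position $\sigma_g$ of every entry $g$. To see this, complete the window $(\sigma_g-r',\sigma_g+r']$ to a run of blocks. By the remark, each of the two added pieces has $\lambda$-density less than $\exp(-\eta_1r')$ with probability at most $\exp(-\eta_1r')$. Passing from $\lambda$ to Lebesgue measure costs a factor $O(2^{2(1-s)r'})$.

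{\it Forbidden sets.} Fix two different entries $e,e'$. Let $\mathcal S$ be the set of sites with $\min\sigma\ge\delta T$ and $a(\sigma)\le(1-\delta)T$, for which $\sigma_e$ and $\sigma_{e'}$ are at distance more than $K_1\ell$ from $W\Z$. If $\delta$ is small and $M$ is large, then (\ref{sums}) and its proof give
\begin{equation}\label{total}
\sum_{\sigma\in\mathcal S}p_\sigma\ge(\kappa c-\varepsilon_0/2)T\ln2 .
\end{equation}

For $\sigma\in\mathcal S$ shrink both $\mathcal D$ (about its centre) and $\delta_\sigma$ by the factor $1-|\sigma|^{-1/2}$ in the definition of $B(\delta_\sigma)$. Consider the set of lattices which meet the smaller body. Let $f^-_\sigma$ be $1$ on this set and $0$ outside its $1/|\sigma|$-neighbourhood. Let $f^+_\sigma$ be $1$ on the $2/|\sigma|$-neighbourhood and $0$ outside the $3/|\sigma|$-neighbourhood. We take $0\le f_\sigma^\pm\le1$ and $S(f^\pm_\sigma)\ll T$.

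In this section $E_\sigma$ denotes the union of the boxes, with $\sigma_g+\ell$ digits of each entry $g$ fixed, on which $f_\sigma^-(\Lambda_\sigma)$ is not identically zero. Then
$$
f^-_\sigma(\Lambda_\sigma)\le{\bf1}_{E_\sigma}\le f^+_\sigma(\Lambda_\sigma).
$$
Every lattice in the support of $f^+_\sigma$ meets the interior of $B(\delta_\sigma)$. So (A) and (C) give $\langle f^\pm_\sigma\rangle_\sigma=(1+o(1))p_\sigma$.

A point $Y\in E_\sigma$ violates the inequality defining $\mathcal A$ for some $q\ne0$ with $\Pi(q)\le2^{|\sigma|}$ and $\|Y_iq\|\le2^{-\delta T}$. If $\Pi(q)<Q_0$, it also violates this inequality for $Q_0q$, when $T$ is large. Hence $P(E_\sigma)=0$.

Let $\mathcal S_{ij}$ consist of the sites of $\mathcal S$ for which $\sigma_e$ and $\sigma_{e'}$ lie in the $i$-th and $j$-th $W$-blocks. Put
$$
p_{ij}=\sum_{\sigma\in\mathcal S_{ij}}p_\sigma\ll_\delta W^2/T .
$$
Let $x$ be the $i$-th $W$-block of $Y_e$ and $y$ the $j$-th $W$-block of $Y_{e'}$. Condition on the earlier digits of these two entries and on all other entries. Let $\mu,\nu$ be the conditional laws of $x,y$, and put
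$$
z_{ij}=\min\Big(p_{ij},\ \nu\Big\{y:(x,y)\in\bigcup_{\sigma\in\mathcal S_{ij}}E_\sigma\Big\}\Big).
$$
We claim that
\begin{equation}\label{z}
\sum_{i,j}\E z_{ij}\ge\sum_{\sigma\in\mathcal S}p_\sigma(1-\beta_\sigma)-o(T).
\end{equation}

{\it Proof of (\ref{z}).} Let $\sigma\in\mathcal S_{ij}$. Fix all entries other than $e,e'$. A {\it large box} is obtained by fixing $\sigma_e-K_1\ell$ digits of $Y_e$ and $\sigma_{e'}-K_1\ell$ digits of $Y_{e'}$. A {\it small box} is defined with $\ell$ in place of $K_1\ell$. On a box put
$$
\|\varphi\|_\square=\sup_{|U|,|V|\le1}\big|{\rm mean}\ \varphi\,U(Y_e)V(Y_{e'})\big| .
$$
Call $\sigma'\ne\sigma$ {\it close} to $\sigma$ if $|\sigma'_g-\sigma_g|\le2\ell$ for all $g$; then $\sigma'-\sigma=O(\ell)$. Put $\varepsilon=2^{-\gamma_1\ell/2}$. Call a large box {\it good} if it has the following two properties.

(a) On this box $\|\varphi(\Lambda_\sigma)-\langle\varphi\rangle_\sigma\|_\square\le\varepsilon$ for $\varphi=f_\sigma^-$, and for $\varphi=f^+_\sigma\cdot(f^+_{\sigma'}\circ g_{\sigma'}g_\sigma^{-1})$ with any close $\sigma'\in\mathcal S$.

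(b) The mean of $\|(f^+_\sigma(\Lambda_\sigma)-\langle f^+_\sigma\rangle_\sigma)\chi\|_\square$ over its small boxes is at most $\varepsilon$. This is required for $\chi=1$, and for $\chi={\bf1}_{E_{\sigma'}}$ whenever $\sigma'\in\mathcal S$ and $\sigma'_g<\sigma_g-2\ell$ for some $g\ne e,e'$.

We show that a point is regular and lies outside the good boxes with probability $o(1)$. For (a) this is the Corollary with $r=K_1\ell$, since $S(\varphi)\le2^{O(\ell)}$ and there are $\ell^{O(1)}$ functions. For (b) with $\chi=1$ it is the Corollary with $r=\ell$.

For the other $\chi$ use the Corollary with $\mathcal E=\{e,e',g\}$ and $r=\ell$. Let $I$ be the cylinder of $Y_g$ of length $\sigma_g-\ell$. We may assume that the mean of $\NN f_\sigma^+(\Lambda_\sigma)$ over the product of the large box and $I$ is at most $\varepsilon^2$. The function $\chi$ does not depend on $Y_g\in I$, while in (\ref{box}) the functions $U,V$ may depend on $Y_g$. So the quantity in (b) has mean at most $8\varepsilon^2$ over $Y_g\in I$. It varies by less than $\varepsilon/2$ on cylinders of length $\sigma_g+\ell$. Hence (b) fails only on a proportion $O(\varepsilon)$ of these cylinders. For regular points this has probability $\ll2^{\eta\ell}\varepsilon$. The sum over all $\sigma'$ is still $o(1)$.

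Let $A_\sigma$ be the set of $x$ for which the window $(\sigma_e-K_1\ell,\sigma_e+K_1\ell]$ has density at most $2^{2\eta K_1\ell}$ under $\mu$. Define $B_\sigma$ in the same way for $\nu$. These densities use a coarser conditioning than the definition of regularity. By the remark they exceed the densities in that definition by a factor $2^{\eta K_1\ell}$ only with probability $o(1)$. Let $G_\sigma$ be the intersection of $A_\sigma\times B_\sigma$ with the union of the good boxes. We have shown that $P(G_\sigma^c)\le\beta_\sigma+o(1)$.

Let $I_{ij}$ be the conditional mutual information of $x$ and $y$. By the chain rule $\sum I_{ij}\le D$. Pinsker's inequality and the Cauchy--Schwarz inequality give
\begin{equation}\label{pinsker}
\E(\mu\times\nu)(G_\sigma^c)\le\beta_\sigma+\sqrt{I_{ij}}+o(1),\qquad\sum_{i,j}p_{ij}\sqrt{I_{ij}}\ll_\delta W\sqrt T=o(T).
\end{equation}

Put $\hat E_\sigma=E_\sigma\cap G_\sigma$. To apply (a) and (b), we restrict $\mu,\nu$ to subsets of $A_\sigma,B_\sigma$ and replace them by their densities at the levels $\sigma_e+K_1\ell$ and $\sigma_{e'}+K_1\ell$. Each application has total error at most $2^{4\eta K_1\ell}\varepsilon=o(T^{-2d})$. So $(\mu\times\nu)(\hat E_\sigma)\ll p_\sigma$, and for every set $A$ of words $x$
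$$
(\mu\times\nu)(\hat E_\sigma\cap\{x\in A\})\ge p_\sigma\big(\mu(A)-(\mu\times\nu)(G_\sigma^c)-o(1)\big).
$$
Moreover, for different $\sigma,\sigma'\in\mathcal S_{ij}$,
\begin{equation}\label{pair}
(\mu\times\nu)(\hat E_\sigma\cap\hat E_{\sigma'})\ll p_\sigma p_{\sigma'} .
\end{equation}
For close sites this follows from (a), (A) and (C), since the two bodies are disjoint. Suppose that the levels of $e$ or of $e'$ differ by more than $2\ell$, and let $\sigma$ have the larger one. Then $\hat E_{\sigma'}$ is a product set on each small box of $\sigma$, and we use (b) with $\chi=1$. In the remaining case we may assume that $\sigma'_g<\sigma_g-2\ell$ for some $g\ne e,e'$. Then $G_{\sigma'}$ is a product set on each small box of $\sigma$, and we use (b) with $\chi={\bf1}_{E_{\sigma'}}$. In the last two cases the main term is at most $\langle f_\sigma^+\rangle_\sigma(\mu\times\nu)(\hat E_{\sigma'})$. This proves (\ref{pair}).

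Now take $A=\{x:z_{ij}<p_{ij}\}$. Since $p_{ij}=o(1)$, the Bonferroni inequality gives
$$
\int z_{ij}\,d\mu\ge p_{ij}\mu(A^c)+\sum_{\sigma\in\mathcal S_{ij}}p_\sigma\big(\mu(A)-(\mu\times\nu)(G_\sigma^c)-o(1)\big).
$$
Together with (\ref{pinsker}) this proves (\ref{z}).

{\it End of the proof.} Let $\varrho_{ij}$ be the conditional $\lambda$-density of the $i$-th $W$-block of $Y_e$, given the earlier digits of $Y_e$, the first $jW$ digits of $Y_{e'}$, and all other entries. By Bayes' formula, $\varrho_{ij}/\varrho_{i,j-1}$ is the conditional probability of $y$ given $x$, divided by $\nu(y)$. Since $P(E_\sigma)=0$, the expectation of $\varrho_{i,j-1}/\varrho_{ij}$, given $x$ and the data which define $\mu,\nu$, is at most $1-z_{ij}\le\exp(-z_{ij})$. Applying this for $j=T/W,\dots,1$ and using $\E\varrho_{i0}^{-1}\le1$, we get
$$
\E\exp(-\xi_i)\le1,\qquad\text{where}\quad\xi_i=\ln\varrho_{i,T/W}-\sum_jz_{ij}.
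$$
Therefore $\E(\xi_i)_+\le\E\xi_i+1$. By (\ref{sums}) we have $\sum_jz_{ij}\le\eta_1W$ for small $c$. So the contribution of the entry $e$ to $\theta(W)$ is at most
$$
\sum_i\E(\xi_i)_+\le D-\sum_{i,j}\E z_{ij}+T/W .
$$
Sum this over $e$, choosing any $e'\ne e$ each time. By (\ref{D})--(\ref{z}),
$$
\theta(\ell)-\delta T\le\theta(W)\le-\tfrac12N\varepsilon_0T\ln2+\frac{Cc}{\eta_1}\,\theta(\ell)+o(T).
$$
For $c\le\eta_1/C$, $\delta<\varepsilon_0/2$ and large $T$ this is impossible. Lemma 5 is proved, and with it Theorems 1 and 2.

\end{document}
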